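\documentclass[11pt,a4paper]{amsart}

\usepackage{a4}
\usepackage{amssymb}

\title{Special Lagrangian cones in $\C^3$ as singular fibres.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{53C38, 32Q65, 53D12}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\diag}{\mathrm{diag}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\newtheorem{theor}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}

\begin{document}
\begin{abstract}
I prove that infinitely many special Lagrangian cones over tori, of unbounded
density, are fibres of special Lagrangian fibrations of $\C^3$. The simplest
of them also occurs in a proper fibration of an open Ricci-flat 3-fold by
special Lagrangian tori. In the opposite direction, infinitely many cones over
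embedded tori have no asymptotically conical smoothing of rate at most zero.
\end{abstract}

\maketitle

\section{Introduction.}

The conjecture of Strominger, Yau \& Zaslow \cite{SYZ} calls for fibrations of
Calabi-Yau 3-folds by special Lagrangian tori, and so raises the question of
what their singular fibres can look like. To first order a singularity is a
special Lagrangian cone in $\C^3$, and there are many candidates. McIntosh
\cite{McI}, with this application in view, classified the cones over tori by
their spectral data. They come in families of every dimension \cite{CarM}, and
there are cones of higher genus as well \cite{HasK,HPO}. But a cone is a local
model for a fibration only if the space around it can be filled by disjoint
special Lagrangian 3-folds, most of them smooth. As far as I know this has been
done for just one non-planar cone with smooth connected link, the cone over a
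flat torus found by Harvey \& Lawson \cite{HarL}.

My main purpose is to do it for infinitely many more. Let $p,q$ be coprime
positive integers with $n=p+q$ odd, and consider the cone
\begin{equation}
\label{eq:K}
K_{p,q}=\{(e^{ipt}x_1,e^{iqt}x_2,e^{-int}x_3):\ t,x_j\in\R,\
px_1^2+qx_2^2=nx_3^2\},
\end{equation}
whose link is an embedded torus. Theorem \ref{th:C3} says that $K_{p,q}$ is the
central fibre of a continuous special Lagrangian fibration $\C^3\to\R^3$. The
singular fibres lie over a graph with one four-valent vertex, and every other
fibre is the product of a circle and a once punctured surface of genus
$(n-1)/2$. Theorem \ref{th:T3} says that $K_{1,2}$ is the tangent cone to a
fibre in a proper special Lagrangian $T^3$-fibration of an open Ricci-flat
3-fold.

I also show that some of the cones classified in \cite{McI} fail a more basic
test. Theorem \ref{th:none} gives infinitely many cones over embedded tori
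which have no asymptotically conical smoothing of rate $\leq 0$, even an
immersed one. These are the smoothings used in Joyce's desingularization theory
\cite{JoyV}. Haskins \& Pacini \cite{HasP}, following a question of Schoen,
found such cones in dimensions six and above, and showed that in dimension
three there is no obstruction to immersed Lagrangian smoothing.

All the cones considered here have a circle of symmetries. Such cones were
described by Haskins \cite{Has1} and Joyce \cite{JoyS,JoyQ}, and Haskins
\cite{Has2} proved that the density and stability index of $K_{p,q}$ grow at
least linearly in $n$. The earlier fibrations also depend on symmetry. Those of
Harvey \& Lawson, Goldstein \cite{Gol} and Gross \cite{Gro} are invariant under
a 2-torus. Joyce \cite{JoyF,JoyU} built many more which are invariant under the
circle with weights $(1,-1,0)$, by solving a nonlinear Cauchy-Riemann equation
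and counting zeroes with winding numbers. His tangent cones are Harvey-Lawson
cones or unions of planes. I use the circle with weights $(p,q,-n)$, whose
symplectic quotients are 4-dimensional orbifolds. There the problem becomes one
about pseudoholomorphic curves, and I borrow two ideas from that subject. One is
that a single sphere of square zero spreads out into a foliation
\cite{Grom,McD,HLS} (see \cite{CJL} for a related argument about special
Lagrangian tori in surfaces). The other is that the winding number of an end
controls its rate of decay \cite{HWZ,Sie}.

A useful picture is the surface $uv=\zeta^n$, fibred by the hyperelliptic
curves $u-v=\mathrm{const}$. A fibration by curves of high genus cannot be
expected to survive once the complex structure is no longer integrable. In our
case, however, the hyperelliptic involution does survive, as an
anti-holomorphic isometry of $\C^3$, and modulo this involution the curves have
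genus zero. Section two sets up the reduction. Section three studies the ends of
the curves, and proves an existence theorem after capping these ends off. The
two fibrations are assembled in section four. Section five, which needs only
section two, treats the cones with no smoothing. The obstruction there is
arithmetic: a smoothing would have to pass through an orbifold point in a way
which no immersed curve can.

\smallskip\noindent
\textbf{Notation.} $\T$ is the diagonal torus in $SU_3$. We write
$z_1z_2z_3=s+ih$ with $s,h$ real. A point $x=(x_1,x_2)\in\R^2$ is identified
with $x_1+ix_2$. Homology and intersection numbers have rational coefficients
unless stated otherwise.

\section{Preliminaries.}

Give $\C^3$ its standard K\"ahler form $\omega$ and the volume form
$\Omega=i\,dz_1\wedge dz_2\wedge dz_3$. A special Lagrangian cycle is a locally
integral current without boundary which is calibrated by $\Re\Omega$. Its
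volume in the ball $|z|<r$, divided by $4\pi r^3/3$, is non-decreasing in $r$.
The limits as $r\to 0$ and $r\to\infty$ are its densities at the origin and at
infinity, and the latter is at least $1$ for a non-zero cycle. As in
\cite{JoyF}, a special Lagrangian fibration is a continuous surjection whose
fibres are the supports of such cycles. I call a fibre singular if it is not an
embedded submanifold. A 3-fold is asymptotic to a cone with rate $\gamma$ if,
outside a compact set, it is a graph over the cone of size $O(r^{\gamma-1})$
and slope $O(r^{\gamma-2})$.

\subsection{Reduction by a circle.}

Fix coprime $p,q>0$ and put $n=p+q$. Let $G\subset\T$ be the circle with
weights $(p,q,-n)$ and let $\xi$ be its generating vector field. Set
\[
\mu=p|z_1|^2+q|z_2|^2-n|z_3|^2,\qquad Y_c=\mu^{-1}(c)/G.
\]
The action is free off the coordinate axes. For $c\neq0$ the axes give the
\textit{axial points} of the orbifold $Y_c$. There is one, of order $n$, when
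$c<0$ and there are two, of orders $p$ and $q$, when $c>0$. The cone $Y_0$ is
smooth away from its vertex.

The forms $\omega$ and $\iota_\xi\Omega$ descend to closed forms on $Y_c$, and
the second is $|\xi|$ times a unit complex volume form. Hence
$\varpi=\Re\iota_\xi\Omega$ is $|\xi|$ times the Hermitian form of an
orthogonal almost complex structure $J$, whose complex lines are the planes on
which $\omega$ and $\Im\iota_\xi\Omega$ vanish. So a surface in $Y_c$ is a
$J$-curve precisely when its lift to $\C^3$ is special Lagrangian, and then the
lift has volume $2\pi\int\varpi$.

By a \textit{$J$-cycle} I mean a sum, with positive integer multiplicities, of
irreducible $J$-curves without boundary, whose lift is a special Lagrangian
cycle. Densities, tangent cones and convergence as $c$ varies all refer to the
lifts. For other almost complex structures a cycle is simply a locally finite
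sum of closed curves. Two standard facts about almost complex 4-manifolds will
be used, in orbifold charts when necessary.

\smallskip
(A) If $J_j\to J$ uniformly, with $J$ smooth, then $J_j$-cycles of locally
bounded area subconverge to a $J$-cycle, both as currents and as closed sets.
This combines the compactness theorem for integral currents, the monotonicity
lemma and the regularity theorem of \cite{RivT}.

(B) Cycles with no common component meet in isolated points. Each local
intersection number is positive, and is $1$ only at a transverse intersection
of smooth points \cite{MicW}. Being linking numbers, these are preserved under
the convergence in (A).

\begin{lem}
\label{lem:count}
A family of pairwise disjoint singular curves in an almost complex 4-manifold
is countable.
\end{lem}
\begin{proof}
In each curve choose either two parametrized discs with an isolated
intersection, or one injective disc with a critical point. The space of
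continuous discs is separable, so in an uncountable family one of these choices
is a uniform limit of others. For a pair of discs this contradicts (B). Suppose
discs $\phi_j$ tend to a disc $\phi$ with a critical point, and are disjoint
from it. By \cite{MicW} the image of $\phi$ meets a small ball in the cone on a
non-trivial knot. Under $\phi_j$ a small loop about the critical point goes to
a curve which lies in the peripheral torus of this knot, up to homotopy, and
runs once along the knot. It is contractible in the knot complement, which
contradicts the loop theorem.
\end{proof}

Where $z_j\neq0$ we obtain an orbifold chart by requiring $z_j>0$. Its
coordinates are $(\eta_1,\eta_2)=(z_3,z_2)$, $(z_1,z_3)$, $(z_1,z_2)$ for
$j=1,2,3$ respectively. At an axial point $\iota_\xi\Omega$ is a positive
multiple of $d\eta_1\wedge d\eta_2$. It follows that
\[
X_+=\eta_1+i\bar\eta_2,\qquad X_-=\bar\eta_1+i\eta_2
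\]
are $J$-linear at that point. For $c\leq0$ the third chart identifies $Y_c$
with $\C^2/\Z_n$.

Put $\nu=(|z_1|^2-|z_2|^2)/3n$ and $\zeta=(\nu,s)$. The map
$(\zeta,h):Y_c\to\R^3$ is the quotient by the circle $\T/G$, which acts freely
off the axial points and the vertex. The fibres of $\zeta$ are $J$-curves,
since they lift to the fibres of the Harvey-Lawson fibration. We orient $\R^2$
so that the local degree of $\zeta$ on a curve is its intersection number with
the fibre.

\subsection{The quadrics.}

Let $Q_c\subset Y_c$ be the image of the real quadric $\R^3\cap\mu^{-1}(c)$. It
is the fixed set of complex conjugation $\tau$, which preserves $J$, so it is a
$J$-curve. We need an equation for it. Given a positive function $\lambda$ of
$|z_1|,|z_2|,|z_3|$ define
\begin{equation}
\label{eq:u}
u=(\lambda z_1z_3+i\bar z_2)^p(z_1+i\lambda\bar z_2\bar z_3)^q,\qquad
v=u\circ\tau,\qquad y=u-v.
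\end{equation}
Unless I say otherwise $\lambda=1/|z|$.

\begin{lem}
\label{lem:y}
For any $\lambda$ the functions $u,v,y$ are $G$-invariant, $|u|-|v|$ has the
sign of $h$, and $u\neq0$ on $\{h\geq0\}$ off the axes. The zero set of $y$ is
$G\cdot\R^3$, and for smooth $\lambda$ it is cut out transversally off the
axes. For $\lambda=1/|z|$, near an axial point of order $a$,
\begin{equation}
\label{eq:model}
y=C(X_+^a-X_-^a)+O(|\eta|^{a+1}),\qquad C\neq0.
\end{equation}
\end{lem}
\begin{proof}
Under $\T$ the function $u$ transforms by the character $t_1^nt_3^p$, whose
kernel is $G$, and $v$ transforms by its inverse. The squared modulus of each
bracket in (\ref{eq:u}) exceeds that of the corresponding bracket of $v$ by
$4\lambda h$. If the first bracket vanishes then $s+ih=-i|z_2|^2/\lambda$, and
if the second does then $s+ih=-i|z_1|^2/\lambda$. In either case $h\geq0$ puts
$z$ on an axis. Thus $y$ can vanish only where $h=0$. Each $\T$-orbit there
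contains a real point, at which $u=v$. Off the axes $y$ therefore has exactly
two zeroes on each orbit of $\T/G$, and these are the real points. At such a
point $\log|u/v|$ is a positive multiple of $h$ to first order, while
$\arg(u/v)$ has non-zero derivative along the orbit. This gives transversality.
Finally, (\ref{eq:model}) follows by substitution in each chart.
\end{proof}

The functions $\lambda$ form a convex set, so winding numbers of $y$, and of
$u$ in $\{h>0\}$, do not depend on $\lambda$. In the chart $z_3>0$ we may
compute them with $\lambda=1/z_3$, for which
\begin{equation}
\label{eq:homot}
u=X_+^n,\qquad y=X_+^n-X_-^n.
\end{equation}

Now suppose $n$ is odd. Then $Q_c$ is irreducible, and $Q_0$ lifts to the cone
$K=K_{p,q}$, whose density will be called $\Theta$. Let $g=\diag(-1,-1,1)$ and
\[
\sigma(z)=g\bar z=(-\bar z_1,-\bar z_2,\bar z_3).
\]
This involution of $Y_c$ preserves $J$, $\varpi$, $\zeta$ and $y$, and reverses
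$\omega$. The map $\zeta$ has degree two on $Q_c$, with the $\sigma$-orbits as
its fibres. The fixed set of $\sigma$ is the $J$-curve
$\Lambda_c=\diag(i,-i,1)Q_c$. On it $y=2u$, so it meets $Q_c$ only on the axes.
In the chart at a point of order $a$ each of the two curves has $a$ smooth
branches, and they are all mutually transverse. This is also true at the
vertex, with $a=n$. Hence
\begin{equation}
\label{eq:QL}
Q_c\cdot\Lambda_c=\sum a^2/a=n.
\end{equation}
For $c\leq0$ the space $Y_c$ is contractible. For $c>0$ it retracts to the
sphere $\{z_3=0\}$, whose orientation $\sigma$ reverses. In either case
\begin{equation}
\label{eq:H2}
H_2(Y_c)^\sigma=0.
\end{equation}

\subsection{Invariant cones.}

Here $n$ may have either parity. Let $\kappa=(q+n,-p-n,p-q)$. The $G$-invariant
special Lagrangian cones are swept out by the solutions of
\begin{equation}
\label{eq:ode}
\dot z_1=\kappa_1\overline{z_2z_3},\quad
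\dot z_2=\kappa_2\overline{z_3z_1},\quad
\dot z_3=\kappa_3\overline{z_1z_2}
\end{equation}
in $\mu^{-1}(0)\cap S^5$ (cf.\ \cite{Has1,JoyS}). Indeed $\dot z$ may be taken
Hermitian orthogonal to $z$ and $\xi$, and $\Omega$ then fixes its phase. A
dilation invariant $J$-cycle is thus a finite sum of cones over closed orbits of
this flow in $Y_0$. Along a solution $h$ is constant,
$|z_j|^2=\frac13+\kappa_j\nu$, and
\begin{equation}
\label{eq:oval}
\dot\nu=2s,\quad \dot s=P'(\nu),\quad
s^2+h^2=P(\nu):=\textstyle\prod_j(\frac13+\kappa_j\nu).
\end{equation}
So for $|h|<h_*=1/\sqrt{27}$ the point $\zeta$ runs round an oval enclosing the
origin, and for $|h|=h_*$ it stays at the origin. We have
$\frac{d}{dt}\arg z_j=-h\kappa_j/|z_j|^2$ and $\kappa=3(n,0,p)-(p+n)(1,1,1)$.
Therefore, for $h\neq0$,
\begin{equation}
\label{eq:wind}
3\frac{d}{dt}\arg(z_1^nz_3^p)-(p+n)\frac{d}{dt}\arg(s+ih)
=-h\sum_j\frac{\kappa_j^2}{|z_j|^2}.
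\end{equation}
For $0\leq h<h_*$ let $-2\pi\rho(h)$ be the change in $\arg u$ during one
circuit of the oval.

\begin{lem}
\label{lem:cones}
(i) The function $\rho$ is continuous and positive. Moreover $\rho(0)=n/2$, and
$\rho(h)\to\sqrt{(p^2+pq+q^2)/3}$ as $h\to h_*$.\\
(ii) If $n$ is odd then $y$ has negative winding number along every closed
orbit other than the link of $K$.
\end{lem}
\begin{proof}
On $\{h>0\}$ the ratio $u/z_1^nz_3^p$ is a non-vanishing function on a simply
connected orbit space, and $s+ih$ does not wind. So $\rho(h)$ can be computed
from (\ref{eq:wind}), and it is positive. When $h=0$ we can use a real
solution. Then $(x_1,x_2)$ makes half a turn in each circuit, and
(\ref{eq:homot}) gives $|\rho(0)|=n/2$. Continuity fixes the sign. As
$h\to h_*$ the angular frequency of (\ref{eq:oval}) tends to
$\sqrt{2/3}\,|\kappa|$, while $\arg(z_1^nz_3^p)$ decreases at a rate tending to
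$|\kappa|^2/\sqrt{27}$. Since $|\kappa|^2=6(p^2+pq+q^2)$ this proves (i).

For $0<h\leq h_*$ the function $y$ winds as $u$ does, so (ii) follows from
(\ref{eq:wind}). The case $h<0$ follows by applying $\tau$, which preserves the
flow and changes the sign of $y$. An orbit with $h=0$ is the image of the real
orbit under an element of $\T$. On it $y$ is a constant multiple of $u$, and
the constant is zero only for the real orbit.
\end{proof}

\section{Curves which avoid the quadric.}

In this section and the next $n$ is odd. With \S\ref{ss:T3} in mind, in every
statement which concerns only a neighbourhood of the origin I allow $\omega$ to
be any Calabi-Yau K\"ahler form for $\Omega$ whose metric is invariant under
$G,\tau,g$ and Euclidean at the origin. Then $\mu$ is its moment map. The sets
$Q_c$ and $\Lambda_c$ are still $J$-curves, being fixed sets, and $y$ still
defines $Q_c$. Under dilation everything converges smoothly to the Euclidean
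picture.

\subsection{Asymptotics.}

Say that a cycle is a \textit{graph near infinity} if, outside a compact set,
it is the image of a surface
\[
\{(z_1,z_2)=(x_1+i\beta_1(x),\,x_2+i\beta_2(x)):\ x\in\R^2,\ |x|>R\}
\]
in the chart $z_3>0$, where $|x|^{j-1}|\nabla^j\beta|\to0$ for all $j\geq0$.
Graphs near the vertex of $Y_0$ are defined likewise. By Allard's theorem
\cite{All} a cycle is such a graph as soon as all its tangent cones there equal
$K$ with multiplicity one. Write $x=e^{t+i\theta}$ and
\[
D_\beta=x(\beta_1-i\beta_2).
\]
When $\beta$ has no zeroes on the end, its \textit{index} $k(\beta)$ is the
winding number of $D_\beta$ as $\theta$ increases. Since
$X_+-X_-=2i(\beta_1-i\beta_2)$ and $X_\pm\sim x$, equation (\ref{eq:homot})
shows that the winding number of $y$ on the graph is
\begin{equation}
\label{eq:index}
k(\beta)+n-2.
\end{equation}

By \cite{McL} the linearized equation on $K$ says that
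$\beta_1dx_1+\beta_2dx_2$ pulls back to a closed and coclosed 1-form. The
$G$-invariant eigenfunctions $\phi$ on the link solve a periodic
Sturm-Liouville problem. Its eigenvalues satisfy
$0=e_0<e_1\leq e_2<e_3\leq e_4<\cdots$, and the eigenfunctions for $e_{2m-1}$
and $e_{2m}$ have exactly $2m$ zeroes, all simple. The homogeneous solutions of
the linearized equation are a harmonic 1-form on the link, of degree $0$, and
the forms $d(r^\gamma\phi)$ with $\gamma(\gamma+1)=e_j$, $\gamma\neq0$. None of
these has a zero. Those of degree $0$ and $-1$ have index $0$. If $\phi$ has
$2m$ zeroes then $d(r^\gamma\phi)$ has index $m$ for $\gamma>0$ and index $-m$
for $\gamma<-1$. So each integer $k$ is the index for exactly two degrees
$\gamma_k^-\leq\gamma_k^+$, counted with multiplicity, and
\begin{equation}
\label{eq:order}
\gamma_k^+<\gamma_{k+1}^-,\qquad \gamma_0^-=-1,\quad\gamma_0^+=0.
\end{equation}

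\begin{lem}
\label{lem:asym}
Let $\beta\neq\beta'$ define two $J$-curves which are graphs near infinity, or
near the vertex. Then $\beta-\beta'$ has no zeroes far enough along the end. If
$k$ is its index then all limit values of $t^{-1}\log|D_{\beta-\beta'}|$ lie in
$[\gamma_k^-,\gamma_k^+]$.
\end{lem}
\begin{proof}
The function $D=D_{\beta-\beta'}$ solves a real linear elliptic $2\times2$
system on a half cylinder, whose coefficients converge smoothly to those of the
linearized equation. After a bounded change of frame this reads
$\bar\partial D=AD$ with $A$ bounded. Here $\bar\partial$ refers to a conformal
structure which is uniformly equivalent to the standard one and has bounded
derivatives. Its uniformizing coordinate $w\in\C/2\pi i\Z$ is therefore
bi-Lipschitz to $t+i\theta$ along the end. The kernel $\coth((w-w')/2)$, less
its value at one fixed $w$, gives a solution of $\bar\partial E=A$ with bounded
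oscillation on each annulus of unit length. Then $De^{-E}$ is holomorphic and
grows at most exponentially, so it is asymptotic to a non-zero multiple of some
$e^{mw}$. Thus $D$ eventually has no zeroes, and $\log|D|$ has bounded
oscillation on unit annuli.

Consequently the normalized translates of $D$ subconverge to solutions
$D_\infty$ of the linearized equation on the whole cylinder. These have no
zeroes, index $k$ and at most exponential growth. Each is a finite sum of
homogeneous solutions. Its terms of highest and lowest degree dominate at the
two ends, so both have index $k$. By (\ref{eq:order}) only the degrees
$\gamma_k^\pm$ occur. So for $T>0$ the ratio
$\|D_\infty(T,\cdot)\|/\|D_\infty(0,\cdot)\|$ lies between
$C^{-1}e^{\gamma_k^-T}$ and $Ce^{\gamma_k^+T}$, with $C$ independent of $T$ and
$D_\infty$. The same bounds, with $2C$, hold for
$\|D(t+T,\cdot)\|/\|D(t,\cdot)\|$ far along the end. Iterate them and then let
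$T\to\infty$.
\end{proof}

\begin{lem}
\label{lem:key}
Let the $J$-cycle $F$ be a limit, as in (A), of cycles in $Y_{c_j}$ which are
disjoint from $Q_{c_j}$. These may be defined in a ball about the origin or in
balls which exhaust $\C^3$. Suppose $F$ does not contain $Q_c$. Then:\\
(i) $F$ is disjoint from $Q_c$, except possibly at the vertex;\\
(ii) if $c=0$ and $F$ has density less than $\Theta+1$ at the origin, then $F$
misses the vertex too;\\
(iii) if $F\neq0$ is defined in all of $Y_c$ and has density less than
$\Theta+1$ at infinity, then $F$ is a graph near infinity, of index $2-n$.
\end{lem}
\begin{proof}
Part (i) follows from (B). On the approximating cycles $y$ has no zeroes. By
Stokes' theorem its total winding number on $F\cap\{|z|=r\}$ is therefore zero
for almost every $r$. Let $C$ be a tangent cone to $F$, either at infinity or,
if $F$ contains the vertex, at the origin. If $K$ were not a component of $C$
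then $y$ would have no zeroes on the link of $C$, and total winding number zero
there. This contradicts lemma \ref{lem:cones}. Any further component would add
at least $1$ to the density, so $C=K$. Hence $F$ is a graph, and its index is
$2-n$ by (\ref{eq:index}). This proves (iii). At the vertex we would have
$D_\beta=o(e^{2t})$ as $t\to-\infty$. Lemma \ref{lem:asym}, with $\beta'=0$,
would give $\gamma^+_{2-n}\geq2$, contrary to (\ref{eq:order}).
\end{proof}

\subsection{Closing up the quadric.}

To find curves which avoid $Q_c$ we first make it compact. A \textit{closure}
is a family of spaces $N_c$, for small $|c|$. Each is the union of the part of
$Y_c$ in a fixed small ball $B$ about the origin and a tube around a disc, the
disc being attached along the boundary of $Q_c\cap B$. We ask that $\varpi$,
$J$ and $\sigma$ extend as a symplectic form, a compatible almost complex
structure $J_c$ and an involution preserving both, all smooth in $c$ away from
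the origin. We also ask that:

\smallskip
(a) the union $\hat Q_c$ of $Q_c\cap B$ and the disc is a $J_c$-curve;

(b) $\sigma$ acts on the disc by a half turn, and its fixed set in the tube is
one normal disc $\Delta$;

(c) $y$ extends along the tube as a $\sigma$-invariant function which vanishes
transversally on the disc.

\begin{lem}
\label{lem:closure}
The Euclidean structure has a closure.
\end{lem}
\begin{proof}
Near $|z|=1$ the orbits of the complexification of $G$ identify $Y_c$ with
$Y_0$ for small $c$. This identification preserves $\varpi$, $\sigma$ and the
quadric. Near the circle $Q_0\cap\{|z|=1\}$ the involution acts freely. Apply
the symplectic neighbourhood theorem in the quotient by $\sigma$, using the
normal framing given by $y$. It identifies a neighbourhood of the circle with
the product of an annulus and a small disc, where $\sigma$ acts by a half turn
of the annulus. Extend the annulus outwards to a disc, keeping the product
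form, and then extend $J$ so that (a) holds.
\end{proof}

Fix any closure. Up to homotopy $N_c$ is $Y_c$ with a 2-cell attached, so by
(\ref{eq:H2}) the class of $\hat Q_c$ spans $H_2(N_c)^\sigma$. Also
$\hat Q_c\cdot\Delta=1$. Extend the quotient metrics over the tube and let
$W_c$ be the closed $\epsilon$-neighbourhood of $\hat Q_c$. We take $\epsilon$
so small that $W_c$ is compact, and that every $J_0$-cycle in $W_0$ whose
$\varpi$-area is at most that of $\hat Q_0$ has density less than $\Theta+1$ at
the origin. This is possible because, as $\epsilon\to0$, such cycles
subconverge to $0$ or $\hat Q_0$, and density is upper semicontinuous.

We will use $\sigma$-invariant almost complex structures $J$ which are
uniformly close to $J_c$ and equal to it near $\hat Q_c$. For all of these
$\Delta$ and $\Lambda_c$ are $J$-curves. Call a compact $J$-cycle $F$
\textit{admissible} if it is $\sigma$-invariant, lies in
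$W_c\setminus\hat Q_c$ and has $F\cdot\Delta=1$. Such an $F$ is homologous to
$\hat Q_c$ and disjoint from it, so its class has square zero. If $F'$ is a
component of $F$ then $F'+\sigma F'$ has positive area. Its class is thus a
positive multiple of that of $\hat Q_c$, and so $F'$ meets $\Delta$. Therefore
$F$ is irreducible with multiplicity one. By (B), distinct admissible curves
for the same $J$ are disjoint.

\begin{lem}
\label{lem:compact}
Let $F_j\subset N_{c_j}$ be admissible for $J_j$. Suppose that $c_j\to c$ and
$|J_j-J_{c_j}|\to0$, or that $c_j=c\neq0$ and $J_j\to J$. Then a subsequence
converges to $\hat Q_c$ or to an admissible curve. If the distance from $F_j$
to $\hat Q_{c_j}$ tends to zero then the limit is $\hat Q_c$.
\end{lem}
\begin{proof}
The area of $F_j$ is that of $\hat Q_{c_j}$. So by (A) there is a
$\sigma$-invariant limit $F\subset W_c$, with $F\cdot\Delta=1$ and area at most
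that of $\hat Q_c$. If $F$ contains $\hat Q_c$ it must equal it. If not, it is
disjoint from $\hat Q_c$ by (B), lemma \ref{lem:key} and the choice of
$\epsilon$. In that case the $F_j$ stay away from $\hat Q_{c_j}$. This holds
near the vertex too, since they are connected and eventually miss a small
sphere about it.
\end{proof}

\begin{prop}
\label{prop:exist}
There are $\delta,c_0>0$ such that, for $|c|<c_0$, every point of
\[
U_c=\{z\in N_c:0<\mathrm{dist}(z,\hat Q_c)<\delta\}
\]
lies on exactly one admissible $J_c$-curve. For each $c\neq0$ all but countably
many of these curves are smooth, of genus $(n-1)/2$.
\end{prop}
\begin{proof}
By lemma \ref{lem:compact} we can choose $\delta$ so that, whenever
$|c|<\delta$ and $|J-J_c|<\delta$, every admissible curve which meets $U_c$
stays within $\epsilon/2$ of $\hat Q_c$. Fix a small $c\neq0$. The set $U_c$ is
a connected 4-manifold.

\textit{A first curve.} For small $b\neq0$ let $F_b$ be the level set $\{y=b\}$
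near $\hat Q_c$. As $b\to0$ it converges smoothly to $\hat Q_c$ away from the
axial points. Near an axial point, (\ref{eq:model}) shows that $\ker dy$ is
within $O(|\eta|)$ of the kernel of $d(X_+^a-X_-^a)$. The latter is a complex
line for the value of $J_c$ at that point. (If the metric is not Euclidean this
holds up to an error which tends to zero with $c$.) So for small $c$ and then
small $b$ the surface $F_b$ is embedded, meets $U_c$, and has nearly complex
tangent planes. By altering $J_c$ in a thin neighbourhood of $F_b$ we obtain a
path $J^t$, $0\leq t\leq1$, of structures of the permitted kind, with
$|J^t-J_c|<\delta$, such that $F_b$ is admissible for $J^0$ and $J^1=J_c$.

If there are $l$ axial points then their complement in $\hat Q_c$ has Euler
characteristic $2(1-l)+1$. Near a point of order $a$ the surface $F_b$ is the
quotient of the Milnor fibre of $X_+^a-X_-^a$ by a free action of $\Z_a$. This
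has Euler characteristic $2-a$, so $\chi(F_b)=3-n$. By the adjunction formula
every smooth admissible curve $F$, for any $J^t$, has this same Euler
characteristic. So its genus is $(n-1)/2$.

\textit{Deformations.} On such an $F$ the involution $\sigma$ is non-trivial.
At a fixed point it therefore acts by $-1$ on the tangent line and by $+1$ on
the normal line, and $F$ is transverse to the fixed set. By (\ref{eq:QL}) there
are $n+1$ fixed points, whence $F/\sigma$ is a sphere. The normal bundle of $F$
descends to a line bundle of degree zero on this sphere. So the normal
Cauchy-Riemann operator has real index $2$ on $\sigma$-invariant sections. The
zeroes of a non-zero element of its kernel count positively, so there are none.
Hence the kernel has dimension at most $2$. It follows that the operator is
onto and that evaluation at any point is an isomorphism on its kernel. By the
implicit function theorem, as in \cite{Grom,HLS}, a neighbourhood of $F$ is
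foliated by smooth admissible curves, and these persist when $t$ is varied.

\textit{Continuation.} Let $S_t\subset T_t\subset U_c$ be the sets of points
which lie on smooth admissible $J^t$-curves and on arbitrary ones,
respectively. We have just seen that $\{(t,z):z\in S_t\}$ is open, and
$\{(t,z):z\in T_t\}$ is closed by lemma \ref{lem:compact}. By lemma
\ref{lem:count}, $T_t\setminus S_t$ is a countable union of surfaces and
points, so its complement in $U_c$ is connected and dense. In this complement
$S_t$ is open and closed. Therefore $S_t\neq\emptyset$ if and only if
$T_t=U_c$. The first condition is open in $t$, the second is closed, and they
hold for $t=0$. So they hold for $t=1$. Finally, the case $c=0$ follows by
letting $c\to0$ in lemma \ref{lem:compact}.
\end{proof}

\section{Special Lagrangian fibrations.}

\subsection{Fibrations of $\C^3$.}

Here the metric is Euclidean. A \textit{leaf} in $Y_c$ is either $Q_c$ itself,
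or a non-zero $\sigma$-invariant $J$-cycle which is disjoint from $Q_c$ and has
density less than $\Theta+1$ at infinity. By lemma \ref{lem:key} a leaf of the
second kind is a graph near infinity, of index $2-n$. Hence every leaf has
density $\Theta$ at infinity. Since $\C^3$ contains no compact minimal cycles,
every leaf is irreducible with multiplicity one.

\begin{prop}
\label{prop:leaves}
Every point of $Y_c$ lies on exactly one leaf. This leaf depends continuously
on the point and on $c$.
\end{prop}
\begin{proof}
Let $z\notin G\cdot\R^3$ and $c=\mu(z)$. Take the closure of lemma
\ref{lem:closure}. For small $r>0$ proposition \ref{prop:exist} gives an
admissible curve $F_r$ through $rz$, and $F_r\to\hat Q_0$ by lemma
\ref{lem:compact}. By monotonicity the dilates $r^{-1}(F_r\cap B)$ have volume
ratios at most $\Theta+o(1)$. So they subconverge to a $\sigma$-invariant
$J$-cycle $F\subset Y_c$ through $z$, with density at most $\Theta$ at
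infinity. If $F$ contained $Q_c$ it would equal $Q_c$, which does not pass
through $z$. So $F$ is a leaf by lemma \ref{lem:key}. The same reasoning shows
that leaves through a convergent sequence of points subconverge to a leaf
through the limit. Continuity will therefore follow from uniqueness.

Let $F,F'$ be distinct leaves other than $Q_c$, given near infinity by
$\beta\neq\beta'$. Cut $\beta'$ off to zero on a distant annulus. This changes
$F'$ into a $\sigma$-invariant surface $F''$ which agrees with $Q_c$ near
infinity. By (\ref{eq:H2}) we have $F\cdot F''=F\cdot Q_c=0$. The coordinates
$(x,\beta_1-i\beta_2)$ give the complex orientation, so the annulus contributes
$k(\beta)-k(\beta-\beta')$ to $F\cdot F''$. Hence
\[
F\cdot F'=k(\beta-\beta')-(2-n).
\]
By lemma \ref{lem:asym} both $D_\beta$ and $D_{\beta'}$ have exponent at most
$\gamma^+_{2-n}$, and therefore so does their difference. The same lemma and
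(\ref{eq:order}) now give $k(\beta-\beta')\leq2-n$. Thus $F\cdot F'\leq0$, and
the two leaves are disjoint by (B).
\end{proof}

\begin{theor}
\label{th:C3}
Let $p,q$ be coprime positive integers with $n=p+q$ odd. There is a special
Lagrangian fibration $f=(\mu,b):\C^3\to\R\times\C$ with the following
properties.\\
(i) $f^{-1}(0,0)=K_{p,q}$.\\
(ii) The fibres are connected and $G$-invariant. They vary continuously as
currents of multiplicity one, and are permuted by dilations. Each is asymptotic
to $K_{p,q}$ with rate $0$, and with rate $-1$ if it lies in $\mu^{-1}(0)$.\\
(iii) The singular fibres lie over four arcs which meet at the origin, namely
the two halves of the line $b=0$ and two arcs $\{(c,\pm b_0(c)):c>0\}$.\\
(iv) Every other fibre is an embedded submanifold, diffeomorphic to the product
of $S^1$ and a once punctured surface of genus $(n-1)/2$.
\end{theor}
\begin{proof}
Let $F$ be a leaf. Because $F$ is asymptotic to $Q_c$, the map
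$\zeta:F\to\R^2$ is proper and has degree two. Its local degrees are positive,
and $\sigma$ has only finitely many fixed points on $F$. So the fibres of
$\zeta|_F$ are exactly the $\sigma$-orbits, and $\zeta:F/\sigma\to\R^2$ is a
homeomorphism.

In particular $F$ meets the cylinder $\{\zeta=(0,1)\}$ in one $\sigma$-orbit.
This cylinder has coordinates $h$ and $\psi=\arg(z_1^nz_3^p)$, in which
$\sigma(h,\psi)=(-h,\pi-\psi)$. So $\sinh(h+i\psi)$ identifies its quotient by
$\sigma$ with $\C$. Define $b(z)$ to be the value of $\sinh(h+i\psi)$ where the
leaf through $z$ meets the cylinder. By proposition \ref{prop:leaves} and (B),
$f=(\mu,b)$ is a continuous surjection whose fibres are the lifts of the
leaves. The leaf $Q_c$ has $b=0$, and $b\circ g=-b$. Dilations clearly take
leaves to leaves. The lift of $Q_c$ is asymptotic to $K$ with rate $0$. Since
$\gamma_{2-n}^+<-1$, every leaf has $\beta=O(|x|^{-2})$, and elliptic estimates
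give the corresponding decay of derivatives. This proves (i) and (ii).

Now let $F\neq Q_c$. Off $\Lambda_c$ the local degree of $\zeta$ is one, so $F$
is smooth there. At a point of $\Lambda_c$ it is smooth if and only if it meets
$\Lambda_c$ with multiplicity one, because a smooth invariant curve is
transverse to the fixed set. Cutting off $\beta$ as before, (\ref{eq:QL}) and
(\ref{eq:H2}) give $F\cdot\Lambda_c=n$. Thus $F$ is smooth precisely when it
meets $\Lambda_c$ in $n$ distinct points. It is then a double cover of the
plane with $n$ branch points. Its lift is a circle bundle over an open surface,
hence trivial. This proves (iv).

It remains to locate the singular leaves. Every $Q_c$ lifts to a singular
fibre. For $c=0$ there are no others, since the dilates of another would
contradict lemma \ref{lem:count}. Let $c\neq0$. The curve $\Lambda_c$ is
parametrized by the quotient $\tilde\Lambda$ of the real quadric by the element
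of order two in $G$. If $c<0$ this element exchanges the two sheets of a
hyperboloid. If $c>0$ it is a half turn of a one-sheeted hyperboloid about the
$x_1$ or $x_2$ axis. In both cases $\tilde\Lambda$ is a plane. It has one point
over the axial points if $c<0$, and three if $c>0$.

The map $b:\tilde\Lambda\to\C$ has finite fibres. It is open and proper,
because every leaf has intersection number $n$ with $\Lambda_c$ and all these
intersections persist for nearby leaves. By Sto\"{\i}low's theorem it is a
branched covering. Its degree is $n$, since all but countably many leaves are
smooth. So its total branching is $n-1$. For $c<0$ all of this occurs over
$b=0$. For $c>0$ the branching over $0$ is $n-3$. The symmetry $g$ forces the
remaining two units to lie over two distinct values $\pm b_0(c)$. As $c$ varies
the corresponding leaves are dilates of one another, so $b_0$ is continuous and
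tends to zero with $c$. This proves (iii).
\end{proof}

None of the cones $K_{p,q}$ is congruent to the Harvey-Lawson cone, since they
are invariant under $z\mapsto-z$ and it is not. Their densities tend to
infinity with $n$ \cite{Has2}, so there are infinitely many up to congruence.

\subsection{A fibration by tori.}
\label{ss:T3}

When $n=3$ the closed curves of proposition \ref{prop:exist} have genus one,
and the closure can itself be obtained by reducing a Calabi-Yau 3-fold.

\begin{theor}
\label{th:T3}
There is a non-compact Ricci-flat K\"ahler 3-fold $M$, with a parallel
holomorphic volume form, and a proper special Lagrangian fibration of $M$ over
an open ball in $\R^3$ such that:\\
(i) the fibres are connected, and over a dense set they are embedded 3-tori;\\
(ii) the central fibre has exactly one singular point, where its tangent cone
is $K_{1,2}$.
\end{theor}
\begin{proof}
\textit{The complex manifold.} Let $\C^*$ act on $\C^3$ with weights
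$(1,2,-3)$. Its invariants are generated by $I_1=z_1^3z_3$, $I_2=z_2^3z_3^2$
and $I_3=z_1z_2z_3$. They define the quotient map
$\pi:\C^3\to Z=\{I_1I_2=I_3^3\}$. Write
\[
z=(tw_1,t^2w_2,t^{-3}),\qquad
\Omega=-3i\,\frac{dt}{t}\wedge dw_1\wedge dw_2.
\]
The plane $w\in\R^2$ maps bijectively to the real points of $Z$, and $(t,w)$
are coordinates over a neighbourhood of $\R^2\setminus0$. In polar coordinates
on $\R^2$ the map $(r,\theta)\mapsto(\sqrt{1-r^2},-\theta)$ is real analytic,
preserves the area form and commutes with $w\mapsto-w$. Take a thin
neighbourhood of the real disc $r<4/5$ in $Z$, and another of the same disc in
a second copy of $\C^2$ with coordinates $w'$. Glue them by the
complexification of this map. We obtain a complex surface $Z'$ with one
singular point, in which the two discs form a sphere $S$. Using the same $t$ on
both sides we likewise glue part of $\C^3$ to part of $\C^*\times\C^2$. The
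result is a complex 3-fold $\pi:M'\to Z'$ to which $\Omega$, the action of
$\C^*$ and the involutions $\tau,g$ all extend.

\textit{The metric.} Patch $\sum(\Im I_j)^2$ and $|\Im w'|^2$ by an invariant
partition of unity on $Z'$. This gives a function $\chi\geq0$ which vanishes
exactly on $S$. Both terms vanish to second order there, so after shrinking
$Z'$ the function $\chi$ is strictly plurisubharmonic off the singular point.
In the same way patch $|z|^2$ and $|t|^2+|t|^{-2}$ to a function $\Phi$ on
$M'$. It equals $|z|^2$ over a neighbourhood of the singular point, and on
every other fibre of $\pi$ it is a proper, strictly convex function of
$\log|t|$.

Choose $R$ so large that $\{\Phi<R\}$ meets every fibre over $S$. Off the
singular fibre the kernel of $i\partial\bar\partial\chi$ is tangent to the
fibres of $\pi$, and there $i\partial\bar\partial\Phi$ is positive. So for
large $C$ the domain
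\[
\mathcal{D}=\{\Phi+C\chi<R\}
\]
is relatively compact and $\Phi+C\chi$ is strictly plurisubharmonic on its
closure. By decreasing $R$ slightly we may assume its boundary is smooth.
Consider the Dirichlet problem in which $\varphi=0$ on $\partial\mathcal{D}$
and $\omega=i\partial\bar\partial\varphi$ is a K\"ahler form whose volume form
is the one determined by $\Omega$. On a compact complex manifold with boundary
this has a unique smooth solution provided there is a smooth strictly
plurisubharmonic subsolution \cite{CKNS,GuaL}. A large multiple of
$\Phi+C\chi-R$ is one. So $\mathcal{D}$ carries a Ricci-flat metric, and by
uniqueness $\varphi$ is invariant under $G,\tau,g$. As the weights are
distinct, the metric is diagonal at the origin. Rescaling the $z_j$ by positive
constants makes it Euclidean there.

\textit{The closure.} Up to a constant factor the moment map is
$\mu=\partial\varphi/\partial\log|t|$. Over a smooth point of $Z'$ near $S$ the
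fibre of $\mathcal{D}$ is an annulus. On it $\varphi$ is strictly convex in
$\log|t|$ and vanishes at both ends, so it contains exactly one $G$-orbit with
$\mu=0$. These orbits tend to the origin as we approach the singular point,
since the local level set $\mu=0$ already supplies one in each nearby fibre.
Hence, for small $c$, the quotient $\mu^{-1}(c)/G$ contains the union $N_c$ of
$Y_c\cap B$ and a tube, which $\pi$ identifies with a neighbourhood of the rest
of $S$.

The reduced structures make $N_c$ a closure. For (a), the curve $\hat Q_c$ is
the fixed set of $\tau$. For (b), we have $\Delta=\{\Re w'=0\}$. For (c),
equation (\ref{eq:index}) says that the normal framing defined by $y$ has index
$-1$. Multiplication by $i$ identifies the normal and tangent bundles of $S$,
and takes this framing to that given by the vector field
$x^2\,\partial/\partial x$. That field extends over the disc at infinity
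without zeroes, and the corresponding normal field is $\sigma$-invariant.

\textit{The fibration.} By proposition \ref{prop:exist} the lifts of the curves
$\hat Q_c$ and of the admissible curves are disjoint special Lagrangian cycles
which cover a neighbourhood $\mathcal{U}$ of the lift of $\hat Q_0$. Each curve
meets $\Delta$ in one point $b$. By lemma \ref{lem:compact} the map $f=(\mu,b)$
is continuous on $\mathcal{U}$. By the same lemma, when $(c,b)$ lies in a small
ball $V$ about $0$ the whole cycle lies in a fixed compact subset of the
interior of $\mathcal{U}$. So $M=f^{-1}(V)$ is open and $f:M\to V$ is proper
and onto. The central fibre is the lift of $\hat Q_0$, which gives (ii). For
$c\neq0$ all but countably many fibres are circle bundles over a 2-torus. The
involution $\sigma$ preserves the orientation of the base and reverses that of
the circles. So the Euler class vanishes and these fibres are 3-tori.
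\end{proof}

\noindent
\textit{Remark.} I do not claim that these fibrations are differentiable, or
that $M$ lies in a compact Calabi-Yau 3-fold. Nor should they be expected to be
generic in the sense of \cite{JoyF}, since they depend on symmetry and the
cones $K_{p,q}$ have stability index at least $12$ \cite{Has2}. They show that
a large index does not by itself exclude a cone from a fibration.

\section{Cones with no smoothing.}

Let $m\geq9$ and take
\[
p=1,\quad q=2m-1,\quad n=2m,\quad k=m+1.
\]
The condition $m\geq9$ is equivalent to $3k^2<p^2+pq+q^2$. Since also $k>n/2$,
lemma \ref{lem:cones} gives a value $h\in(0,h_*)$ with $\rho(h)=k$. Now $u$
transforms by a faithful character of $\T/G$. So an orbit of (\ref{eq:ode})
with this value of $h$ closes up in $Y_0$ after one circuit of the oval. Let
$C_m$ be the cone it sweeps out. Its link is an embedded torus, because $G$
acts freely on $\mu^{-1}(0)\cap S^5$.

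\begin{theor}
\label{th:none}
The cones $C_m$, $m\geq9$, are pairwise non-congruent, and:\\
(i) in the unit ball $C_m$ is not a limit, as a current, of properly immersed
$G$-invariant special Lagrangian submanifolds;\\
(ii) no properly immersed special Lagrangian submanifold of $\C^3$, invariant
or not, is asymptotic to $C_m$ with rate $\leq0$.
\end{theor}
\begin{proof}
Suppose there is a sequence as in (i). By Allard's theorem it converges
smoothly away from the origin. Let $L$ be the part of a late member in the ball
$|z|\leq\frac12$. Its boundary is a single torus and it has no closed
components, so it is connected. Therefore $\mu$ takes a small constant value
$c$ on $L$, and $F=L/G$ is a compact $J$-curve with boundary in $Y_c$. Along
$\partial F$ the function $u$ winds $k$ times, up to sign, and $\zeta$ winds
once round every small point of $\R^2$.

First let $c=0$. Then $0\notin L$, because $G$ has no invariant real 3-plane.
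So $\partial F$ bounds in $(\C^2\setminus0)/\Z_n$, whose fundamental group is
$\Z_n$, and it lifts to a closed loop in $\C^2$. By (\ref{eq:homot}) $n$
divides $k$. This is absurd, as $0<k<n$.

Now let $c\neq0$. We count the zeroes of $u$ on $F$, taking
$\lambda=1/\max|z_j|$ in (\ref{eq:u}). At a zero of $u$ we then have $s=0$, and
the two smallest of the $|z_j|$ are equal. So all zeroes lie on the fibres of
$\zeta$ through the axial points. In the chart at an axial point of order $a$
this fibre is $\{X_+X_-=0\}$, and near it $u$ is $X_+^a$ times a non-vanishing
function. Let $\tilde F$ be the preimage of $F$ in the chart. Since $\zeta$ has
degree one on $F$,
\begin{equation}
\label{eq:sum}
\tilde F\cdot\{X_+=0\}+\tilde F\cdot\{X_-=0\}=a.
\end{equation}
Call the first term $k_a$. It is the number of zeroes of $u$ on $F$ in this
fibre, counted with multiplicity. Thus $k=k_n$ if $c<0$, and $k=k_1+k_{n-1}$ if
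$c>0$.

I claim that $k_a$ never lies strictly between $a/2$ and $2a/3$. If $F$ misses
the axial point then the intersections in (\ref{eq:sum}) form one free
$\Z_a$-orbit, so $k_a$ is $0$ or $a$. Otherwise take a branch of $\tilde F$
through the axial point, with stabilizer $\Z_d$. The function $X_+X_-$ is
invariant, so its order on the branch is a positive multiple of $d$. There are
$a/d$ such branches. By (\ref{eq:sum}) the order is exactly $d$ and there are
no other intersections. Because $L$ is immersed the branch is smooth, so it is
transverse to one of the two discs $\{X_\pm=0\}$. Hence $k_a$ is $a/d$ or
$a-a/d$, with $d\geq2$. This proves the claim.

But $k=m+1$ lies strictly between $n/2$ and $2n/3$, which rules out $c<0$. For
$c>0$ we have $k_1\in\{0,1\}$, so $k_{n-1}$ is $m$ or $m+1$. Both lie strictly
between $(n-1)/2$ and $2(n-1)/3$. This contradiction proves (i).

For (ii) I use the inheritance of symmetry observed by Haskins
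\cite[Prop.\ B.1]{Has2}. Suppose $L$ is asymptotic to $C_m$ with rate $\leq0$.
Then $L$ is connected, with one end, and $\mu$ is bounded on it. Also $\mu$ is
harmonic on any special Lagrangian submanifold. The Harnack inequality on the
connected annuli of the end, together with the maximum principle, shows that
$\mu$ is constant. So $\xi$ is tangent to $L$, and the dilates $rL$, $r\to0$,
contradict (i).

Finally, the identity component of the unitary symmetry group of $C_m$ acts
effectively on a 2-torus, so it is abelian. It therefore lies in $\T$, the
centralizer of $G$ in $SU_3$. It is not all of $\T$, since the $|z_j|$ vary on
the link. So it is $G$, whose weights determine $m$.
\end{proof}

\noindent
\textit{Remark.} The Harvey-Lawson cone has three families of smoothings of
rate $0$, which are essentially its only smoothings \cite{Ima}, and theorem
\ref{th:C3} supplies embedded smoothings of rate $\leq0$ for every $K_{p,q}$.
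So the existence of such smoothings really does vary among the cones over tori.
Theorem \ref{th:none} does not decide whether $C_m$ has a smoothing of positive
rate which is not $G$-invariant.

\end{document}
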